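\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\loc{{\rm loc}}

\title[Generic blow-up]{Generic and exceptional blow-up \\
 for the supercritical Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $d\geq3$ then the parabolic-elliptic Keller--Segel system in $\R^d$ has
an explicit self-similar blow-up solution, and it also admits many other
kinds of blow-up. We prove that the explicit solution describes generic
blow-up in the class of radially nonincreasing data. Among the multiples of
a Gaussian, for example, the only exception is the threshold between global
existence and blow-up.
\end{abstract}

\maketitle
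%------------------------------------------------------------------
\section{Introduction} \label{sec-intro}

We are concerned with the Keller--Segel (or Smoluchowski--Poisson) system
\begin{equation} \label{KS}
\left\{\quad\begin{aligned}
u_t&=\Delta u-\nabla\cdot(u\nabla c),\quad -\Delta c=u,
   &\qquad& x\in\R^d,\ t>0, \\
u(x,0) &= u_0(x), &\qquad& x\in\R^d,
\end{aligned}\right.
\end{equation}
where $d\geq3$ and $c(\cdot,t)$ is the Newtonian potential of $u(\cdot,t)$.
The initial data are taken from the set $X$ of nonzero, nonnegative, radial
and radially nonincreasing functions in $L^1\cap L^\infty(\R^d)$, equipped
with the norm of that space. We write $T=T(u_0)$ for the maximal existence
time. Our aim is to determine how a typical solution with $T<\infty$
blows up.

Two explicit solutions will be important. One is the singular steady state
$u_*(x):=2(d-2)|x|^{-2}$. The other is the self-similar solution $U(x,T-t)$
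of Brenner, Constantin, Kadanoff, Schenkel and Venkataramani \cite{BCKSV},
where
$$ U(x,\tau):=\frac{4(d-2)\,(|x|^2+2d\tau)}{\bigl(|x|^2+2(d-2)\tau\bigr)^2}. $$
If $T<\infty$ then we call the blow-up {\bf fundamental} provided
\begin{equation} \label{fund}
 \frac{u(x,t)}{U(x,T-t)}\to1 \qquad\hbox{as }(x,t)\to(0,T),\ t<T,
\end{equation}
and {\bf exceptional} otherwise. Property \eqref{fund} fixes the rate, the
self-similar profile and the final profile. In particular, it gives
$$ \lim_{t\to T}(T-t)\|u(\cdot,t)\|_\infty=\frac{2d}{d-2},\qquad
   \lim_{x\to0}|x|^2u(x,T)=4(d-2). $$

Blow-up can occur in many other ways. If $d\leq9$ then there are infinitely
many backward self-similar solutions, see \cite{BCKSV,HMV,Se}. If $d\geq11$
then blow-up can be of type II, that is, $(T-t)\|u(\cdot,t)\|_\infty$ can be
unbounded, see \cite{MS07}. There are also collapsing rings
\cite{BCKSV,CGMN}, but these do not lie in $X$. The computations in
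\cite{BCKSV} single out $U$ and the rings as the stable mechanisms, and so
suggest that blow-up in $X$ is generically fundamental.

The rigorous results in this direction are of two kinds. Those of the first
kind are local. The stability of $U$ for $d=3$ was proved by Glogi\'c and
Sch\"orkhuber \cite{GS} for radial perturbations, and by Li and Zhou
\cite{LZ} for nonradial ones. Collot and Zhang \cite{CZ} proved the
finite-codimensional stability of self-similar profiles for $d\geq3$.
Results of the second kind allow large data, but leave the profile
undetermined or need special data. They include criteria for type~I blow-up
\cite{MS11,NS}, the asymptotic self-similarity of type~I blow-up \cite{GMS},
the estimate $u\leq C|x|^{-2}$ \cite{SW}, and the existence of
$\lim_{x\to0}|x|^2u(x,T)$ \cite{BZ}. To our knowledge, the genericity of
\eqref{fund} has been open in every dimension, including $d=3$. We prove it
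for all $d\geq3$.

Writing $r=|x|$, set
$$ m(r,t):=\int_0^r u(\rho,t)\rho^{d-1}\,d\rho,\qquad
   v(r,t):=r^{2-d}m(r,t). $$
Then $u_*$ corresponds to $v\equiv2$. We write $u_0\prec\tilde u_0$ if
$u_0\ne\tilde u_0$ and $m(\cdot,0)\leq\tilde m(\cdot,0)$. A family
$(u_0^\lambda)$ is {\bf increasing} if $u_0^\lambda\prec u_0^{\lambda'}$
whenever $\lambda<\lambda'$.

\begin{theorem} \label{thm-gen}
Let $d\geq3$.

\noindent{\rm(i)} The set of data with fundamental blow-up is open in $X$
and dense in $\{u_0\in X:T(u_0)<\infty\}$.

\noindent{\rm(ii)} If $(u_0^\lambda)$ is a continuous increasing family
in $X$, indexed by a compact interval, then the blow-up is exceptional for
at most finitely many $\lambda$.
\end{theorem}

The proof rests on the following description of fundamental blow-up in terms
of intersections with the singular steady state.

\begin{theorem} \label{thm-char}
Let $u_0\in X$ and $T<\infty$. The blow-up is fundamental if and only if
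there exist $r_0>0$ and $t_0\in(0,T)$ such that
\begin{equation} \label{S}
\left\{\quad\begin{aligned}
&v(r_0,t)>2 \ \hbox{ for all }t\in[t_0,T],\\
&v(\cdot,t_0)-2\ \hbox{ has exactly one zero in $(0,r_0)$, and it is simple.}
\end{aligned}\right.
\end{equation}
\end{theorem}

Exceptional blow-up does occur on every ray in $X$, and the number of
exceptions can be estimated directly from the data. We call a function
unimodal on an interval if it is first nondecreasing and then nonincreasing
there (either part may be absent).

\begin{theorem} \label{thm-ray}
Let $\varphi\in X$ and $u_0=\lambda\varphi$, $\lambda>0$. There exists
$\lambda^*\in(0,\infty)$ such that the following is true.

\noindent{\rm(i)} If $\lambda<\lambda^*$ then $T=\infty$ and
$\|u(\cdot,t)\|_\infty=O(1/t)$. If $\lambda\geq\lambda^*$ then $T<\infty$.

\noindent{\rm(ii)} If $\lambda=\lambda^*$ then the blow-up is exceptional.

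\noindent{\rm(iii)} Assume that $(0,\infty)$ is a union of $n$ intervals on
each of which $v_\varphi(r):=r^{2-d}\int_0^r\varphi\rho^{d-1}\,d\rho$ is
unimodal. Then the blow-up is exceptional for at most $n-1$ values
$\lambda>\lambda^*$.
\end{theorem}

If $\varphi$ is log-concave then one can take $n=1$, see
Example~\ref{exam}. Thus \eqref{fund} holds for \emph{every} multiple of a
Gaussian, or of the indicator function of a ball, above the threshold. The
results are collected in Table~\ref{tab}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|}
\hline
Data & Decay & Fundamental & Exceptional \\ \hline
$X$ & open & open & closed, nowhere dense \\ \hline
$\lambda\varphi$ & $\lambda<\lambda^*$ & all remaining $\lambda$
   & $\lambda^*$ and a locally finite set \\ \hline
$\lambda\varphi$, log-concave & $\lambda<\lambda^*$ & $\lambda>\lambda^*$
   & $\lambda=\lambda^*$ \\ \hline
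\end{tabular}
\medskip
\caption{Behavior of solutions of \eqref{KS} with data in $X$.}
\label{tab}
\end{table}

We take the notion of a strong threshold and a crossing argument from
Quittner's study \cite{Q} of threshold solutions of
$u_t=\Delta u+u^p$. There the zero number is combined with the mass of the
difference of two solutions. A difference which changes sign once is
controlled by its mass \cite[Proposition~2]{Q}, and this makes thresholds
\emph{strong}: every one-sided perturbation changes the fate of the
solution. Moreover, a solution which crosses a steady state once becomes
ordered with it as soon as their central values meet \cite[Lemma~2]{Q}.

We regard each blow-up solution of \eqref{KS} as a threshold for existence
up to its own blow-up time. This threshold is strong
(Proposition~\ref{prop-strong}), which limits the number of exceptions. To
identify the profile, we apply the crossing argument of \cite[Lemma~2]{Q}
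to all steady states concentrated at a small scale, singular ones included
(Lemma~\ref{lem-cross}). It yields the type~I rate and monotonicity in time.
A logistic equation hidden in \eqref{KS} then forces the profile to be $U$.

Theorem~\ref{thm-gen}(ii) has a model in the theorem of Matano and Merle
\cite{MM11} on radial solutions of the supercritical heat equation, and we
owe to that paper the idea of counting exceptional parameters by
intersections with the singular steady state. Their energy estimates are not
used here. Our proofs need the radial monotonicity of the data. We do not
settle the question of genericity outside $X$, where rings compete with $U$.

%=======================================================
\section{Preliminaries} \label{sec-prel}

If $u_0\in X$ then \eqref{KS} has a unique solution in
$L^\infty_\loc([0,T),L^1\cap L^\infty)$. It is smooth and positive for
$t>0$, stays in $X$, and conserves mass. It depends continuously on $u_0$ on
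compact subintervals of $[0,T)$. If $T<\infty$ then $u(0,t)\to\infty$ as
$t\to T$. See \cite{Bi,SW} for these standard facts.

Set $w:=r^{-d}m=r^{-2}v$. Then $u=dw+rw_r$, $w_r\leq0$, $u(0,t)=dw(0,t)$ and
\begin{equation} \label{eqw}
 w_t=w_{rr}+\frac{d+1}r w_r+rww_r+dw^2=\frac{u_r}r+uw .
\end{equation}
This is a parabolic equation for a radial function in $\R^{d+2}$, and it
obeys the comparison principle. With $\xi:=\log r$ it reads
\begin{equation} \label{eqv}
 r^2v_t=N[v]:=v_{\xi\xi}+(d-4+v)v_\xi+(d-2)v(v-2).
\end{equation}
The linearization of \eqref{eqw} is
\begin{equation} \label{lin}
 f_t=f_{rr}+\Bigl(\frac{d+1}r+rw\Bigr)f_r+(rw_r+2dw)f,
\end{equation}
and the difference of two solutions satisfies an equation of the same type.

Since $w\leq\|u_0\|_1r^{-d}$, interior estimates bound each derivative of
$w$ in $[\delta,\infty)\times[\delta,T)$ in terms of $\delta>0$ and
$\|u_0\|_1$. If $T<\infty$ then $w$ therefore extends smoothly to $r>0$,
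$t=T$. The function $w(\cdot,T)$ is positive, and it is real analytic in
$(0,\infty)$ by interior analyticity \cite{Fr}.

We will use three known results. Here $f$ is a solution of \eqref{lin} or a
difference of two solutions of \eqref{eqw}.

\smallskip\noindent
{\bf(Z)} (See \cite{An,CP}.) Consider $f$ on $[a,b]\times[t_0,t_1]$, with
$f\ne0$ for $r=b$. Assume either that $a>0$ and $f\ne0$ for $r=a$, or that
$a=0$ and $f$ is a smooth radial function. Then the number of zeros of
$f(\cdot,t)$ is nonincreasing in $t$ and finite for $t>t_0$. It drops
whenever there is a multiple zero, and a zero at $r=0$ is multiple. A zero
of multiplicity $j$ at a point $r>0$ is preceded by $j$ distinct zeros at
slightly earlier times.

\smallskip\noindent
{\bf(N)} (A consequence of the maximum principle, see \cite{Ma}.) If
$0<t_1<T$, $r_1>0$ and $v(r_1,t_1)\ne2$, then there is a continuous function
$\gamma:[0,t_1]\to(0,\infty)$ with $\gamma(t_1)=r_1$ and
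$v(\gamma(t),t)\ne2$ for all $t$.

\smallskip\noindent
{\bf(B)} (See \cite{ESS}.) Let $F$ be bounded and satisfy
$|F_t-\Delta F|\leq C(|F|+|\nabla F|)$ in
$\{|x|>\delta\}\times[t_1,t_2]$. If $F(\cdot,t_2)=0$ then $F\equiv0$.

\smallskip
Set $g:=1/w$ and $k:=g_r/r\geq0$. Equation \eqref{eqw} becomes
\begin{equation} \label{eqg}
 g_t=rk_r+(d+2)k-d+vk(1-2k).
\end{equation}
Differentiating, we obtain the logistic equation
\begin{equation} \label{eqk}
 k_t=k_{rr}+\Bigl(\frac{d+3}r+rw(1-4k)\Bigr)k_r+\frac{v_r}r\,k(1-2k),
 \qquad \frac{v_r}r=w(2-kv).
\end{equation}
Its constant solution $k\equiv1/2$ corresponds to
$$ W(r,t):=\frac4{r^2-2(d-2)t},\qquad t\leq0, $$
for which $dW+rW_r=U(\cdot,-t)$.

\begin{lemma} \label{lem-small}
Let $t_1\in[0,T)$.

\noindent{\rm(i)} If $v(\cdot,t_1)<2$ in $(0,r_0]$ and
$\sup_{t_1\leq t<T}v(r_0,t)<2$, then $T=\infty$.

\noindent{\rm(ii)} If $v(\cdot,t_1)<2$ in $(0,\infty)$ then $T=\infty$ and
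$u(0,t)=O(1/t)$.
\end{lemma}

\begin{proof}
Let $0<\ell<2$, $\delta>0$ and $0\leq\theta\leq(d-2)(2-\ell)$. Consider
$\bar w:=\ell/(r^2+\delta+\theta(t-t_1))$. For this function $k=2/\ell>1$
and $vk\leq2$, so the right-hand side of \eqref{eqg} is at least
$(d-2)(k-1)\geq\theta/\ell=g_t$. Hence $\bar w$ is a supersolution of
\eqref{eqw}. Recall that $w(\cdot,t_1)$ is bounded and that $v(r,t_1)\to0$
as $r\to\infty$. So we can compare $w$ with $\bar w$, taking $\ell$ close
to~$2$, $\delta$ small, and $\theta=0$ in (i) or $\theta>0$ in (ii).
\end{proof}

The next estimate is due to Souplet and Winkler \cite{SW}. We include a
proof based on \eqref{eqk}.

\begin{lemma} \label{lem-SW}
If $T<\infty$ then there is $\eps>0$ such that $k\geq\eps$ and
$v\leq2/\eps$ in $[0,1]\times[T/2,T)$.
\end{lemma}

\begin{proof}
We have $k(\cdot,t)\not\equiv0$ since the mass is finite. The strong maximum
principle for \eqref{eqk}, regarded as an equation in $\R^{d+4}$, gives
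$k>0$ for $0<t<T$ and also at $(1,T)$. Choose $\eps\in(0,1/2)$ with
$k>\eps$ on the parabolic boundary of $[0,1]\times[T/2,T)$. As long as
$k\geq\eps$ in $[0,1]$, we have $g>\eps r^2/2$, that is, $\eps v<2$. At a
first point with $k=\eps$ we would thus have $kv<2$, and \eqref{eqk} would
give $k_t>0$. This is impossible.
\end{proof}

If $T<\infty$ and $\rho>0$ then we set
$w_\rho(r,t):=\rho^2w(\rho r,T+\rho^2t)$, which solves \eqref{eqw}. We also
use the similarity variables
$$ \Phi(y,s):=(T-t)w(r,t),\qquad y=r/\sqrt{T-t},\quad s=-\log(T-t). $$
The following lemma does not assume that the blow-up is of type~I. Related
results can be found in \cite{GMS,BZ}. The argument through the final
profile and backward uniqueness is modeled on \cite{MM09}.

\begin{lemma} \label{lem-lim}
Let $T<\infty$. As $\rho\to0$, the functions $w_\rho$ converge in
$C^\infty_\loc((0,\infty)\times(-\infty,0])$ to a self-similar solution
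$\bar w(r,t)=|t|^{-1}\Psi(r/\sqrt{|t|})$. In particular, $\Phi\to\Psi$ and
$\Phi_s\to0$ in $C^\infty_\loc(0,\infty)$ as $s\to\infty$. The function
$\phi(y):=y^2\Psi(y)$ is bounded and, with $\xi=\log y$,
\begin{equation} \label{ode}
 \phi_{\xi\xi}+\Bigl(d-4+\phi-\frac{y^2}2\Bigr)\phi_\xi
   +(d-2)\phi(\phi-2)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By scaling invariance, $f:=2w+rw_r+2(t-T)w_t$ solves \eqref{lin}. We have
$rf(r,T)=v_r(r,T)$. Since $v(\cdot,T)$ is positive and vanishes at infinity,
$f(b,T)\ne0$ for some $b>0$. By (Z), the number of zeros of $f(\cdot,t)$ in
$[0,b]$ is bounded for $t$ close to $T$. Hence $v(\cdot,T)$ is monotone near
$r=0$. By Lemma~\ref{lem-SW}, it has a finite limit $\ell$ as $r\to0$.

Lemma~\ref{lem-SW} and interior estimates show that $(w_\rho)$ is precompact
as $\rho\to0$. Each limit $\bar w$ satisfies $\bar w\leq Cr^{-2}$,
$|\bar w_r|\leq Cr^{-3}$ and $\bar w(r,0)=\ell r^{-2}$. By (B), applied for
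every $\delta>0$, any two limits coincide. A rescaling of a limit is again a
limit, so $\bar w$ is self-similar. Equation \eqref{ode} follows from
\eqref{eqv}.
\end{proof}

%=======================================================
\section{Proof of Theorem~\ref{thm-char}} \label{sec-char}

We first describe the steady states with positive density. By \eqref{eqw},
they solve
$$ \hat u_r=-r\hat w\hat u,\qquad \hat m_r=r^{d-1}\hat u,\qquad
   \hat w=r^{-d}\hat m. $$
We always consider such a solution on the maximal interval
$(a,\infty)\subset(0,\infty)$ where $\hat m>0$. The density $\hat u$ is
decreasing there. The functions $\hat v=r^2\hat w$ and $\hat P:=r^2\hat u$
solve the autonomous system
$$ \hat v_\xi=\hat P-(d-2)\hat v,\qquad \hat P_\xi=(2-\hat v)\hat P. $$
The function $E:=\frac12(\hat v-2)^2+\hat P-2(d-2)\log\hat P$ has compact
sublevel sets in $\R\times(0,\infty)$, and $E_\xi=-(d-2)(\hat v-2)^2$. By
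the invariance principle,
\begin{equation} \label{sink}
 (\hat v,\hat P)\to(2,2(d-2))\quad\hbox{as }\xi\to\infty,
\end{equation}
uniformly for initial values in compact subsets of $(0,\infty)^2$.

There are three possibilities at the left endpoint:
\begin{itemize}
\item $a>0$ and $\hat w(a)=0$;
\item $a=0$ and $\hat w(r)\to\infty$ as $r\to0$;
\item $a=0$ and $\hat w$ is one of the regular steady states
$w_\alpha(r)=\alpha w_1(\sqrt\alpha\,r)$, $w_\alpha(0)=\alpha>0$.
\end{itemize}
Indeed, let $a=0$. If $\hat m(0+)>0$ then $\hat w\to\infty$. If
$\hat m(0+)=0$ then $\hat w(0+)=\hat u(0+)/d\in(0,\infty]$. In each of the
three cases, the condition in (Z) at the left end holds for $w-\hat w$ on
compact subintervals of $(0,T)$. In the second case one uses a sufficiently
small positive left endpoint.

In the next three lemmas we assume $T<\infty$ and \eqref{S}.

\begin{lemma} \label{lem-cross}
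Given a compact set ${\mathcal K}\subset(0,\infty)^2$, there exists
$\rho_0\in(0,r_0)$ with the following property. If a steady state satisfies
$(\hat v,\hat P)(\rho)\in{\mathcal K}$ for some $\rho<\rho_0$, then
$w(r_0,t)>\hat w(r_0)$ for $t\in[t_0,T]$. Moreover, $w(\cdot,t_0)-\hat w$
has exactly one zero in $[a,r_0]$ if $a=0$, and exactly two if $a>0$.
\end{lemma}

\begin{proof}
Fix $r_1\in(0,r_0)$ with $r_1^2\|u(\cdot,t_0)\|_\infty<d-2$. Then
$v(\cdot,t_0)<1$ in $(0,r_1]$. By \eqref{sink}, if $\rho_0<r_1$ is small
then $\hat v$ is as close to $2$ in $C^1([r_1,r_0])$ as we wish, and
$\hat P(r_1)>d-2$. Now \eqref{S} gives the inequality at $r_0$. It also shows
that there is exactly one zero in $[r_1,r_0]$.

In $(a,r_1]$ we have $\hat u\geq\hat u(r_1)>u(\cdot,t_0)$. Hence the
difference of masses $\hat m-m(\cdot,t_0)$ is strictly increasing there. It
is positive at $r_1$. At the left endpoint it is negative if $a>0$, and
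nonnegative if $a=0$. So it has one zero in $(a,r_1]$ in the first case and
none in the second. Finally, if $\hat w$ is regular then
$\hat w(0)=\hat u(0)/d>w(0,t_0)$.
\end{proof}

\begin{lemma} \label{lem-mono}
Let $\phi$ be the function in Lemma~\ref{lem-lim}.

\noindent{\rm(i)} We have $\phi>0$. If $(T-t)w(0,t)$ is unbounded then
$\phi\geq2$.

\noindent{\rm(ii)} Let $A\subset(0,\infty)$ be a compact interval. If $t$ is
close to $T$ then $w_t(y\sqrt{T-t},t)\ne0$ for all $y\in A$.
\end{lemma}

\begin{proof}
(i) Set $v_1(r):=r^2w_1(r)$. Lemma~\ref{lem-cross} applies to $w_\alpha$ for
all large $\alpha$, with $\rho=\alpha^{-1/2}$ and ${\mathcal K}$ a single
point. Thus $w(\cdot,t_0)-w_\alpha$ has exactly one zero in $[0,r_0]$. If
$w(0,t)=\alpha$ for some $t>t_0$ then this zero is lost at time $t$, by (Z).
Hence $w(\cdot,t)\geq w_\alpha$ in $[0,r_0]$.

Since $w(0,t)\to\infty$, we can take $\alpha=w(0,t)$ for every $t$ close
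to~$T$. For each fixed $y>0$ and large $s$ this gives
\begin{equation} \label{below}
 y^2\Phi(y,s)\geq v_1\bigl(y\sqrt{\Phi(0,s)}\bigr).
\end{equation}
At the origin we have $w_t\leq dw^2$, so that $\Phi(0,s)\geq1/d$. Both
assertions follow from \eqref{below}, because $v_1>0$ and $v_1(r)\to2$ as
$r\to\infty$.

(ii) The limit density $\bar u=d\bar w+r\bar w_r\geq0$ solves
$\bar u_t=\Delta\bar u+r\bar w\bar u_r+\bar u^2$ for $r>0$. Its self-similar
profile therefore solves a linear homogeneous second order equation. If the
profile had a zero then it would vanish identically. This would give
$\phi=Cy^{2-d}$, which is impossible since $\phi$ is positive and bounded.
Consequently, for $t$ close to $T$ and $\rho=y\sqrt{T-t}$ with $y\in A$, the
points $(v,r^2u)(\rho,t)$ lie in a fixed compact set
${\mathcal K}\subset(0,\infty)^2$.

Let $\hat w$ be the steady state with
$(\hat v,\hat P)(\rho)=(v,r^2u)(\rho,t)$. Then $w(\cdot,t)-\hat w$ and its
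first derivative vanish at $\rho$. By \eqref{eqw}, the second derivative at
$\rho$ equals $w_t(\rho,t)$. If $w_t(\rho,t)=0$ then (Z) yields at least
three zeros of $w(\cdot,t_0)-\hat w$. This contradicts
Lemma~\ref{lem-cross} once $\rho<\rho_0$.
\end{proof}

\begin{lemma} \label{lem-notsing}
We have $\phi\not\equiv2$.
\end{lemma}

\begin{proof}
Suppose that $\Psi=2y^{-2}$. The function $V(y,s):=(T-t)^2w_t$ solves
$$ V_s=V_{yy}+bV_y+(y\Phi_y+2d\Phi-2)V,\qquad
   b:=\frac{d+1}y-\frac y2+y\Phi. $$
As $s\to\infty$, the operator on the right converges to
$$ L:=\partial_y^2+\Bigl(\frac{d+3}y-\frac y2\Bigr)\partial_y
      +\frac{4(d-1)}{y^2}-2. $$
It is symmetric with respect to the weight $y^{d+3}e^{-y^2/4}$, and
$Ly^{-4}=4y^{-6}$. Hence its quadratic form at $y^{-4}h$, where
$h\in C_c^\infty(0,\infty)$, equals
$$ Q(h)=\int_0^\infty\bigl(4y^{-2}h^2-h_y^2\bigr)y^{d-5}e^{-y^2/4}\,dy. $$

We claim that $Q(h)>0$ for some $h$. If $d\geq7$, take $h=1$ cut off near
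$0$ and near $\infty$. The cost of the cut-off at $y\sim\delta$ is
$O(\delta^{d-6})$. If $3\leq d\leq6$ then the best constant in Hardy's
inequality $\int h_y^2y^{d-5}\geq C\int h^2y^{d-7}$ is $(d-6)^2/4<4$. In
this case, take an almost optimal $h$ and rescale it towards the origin.

Thus the largest Dirichlet eigenvalue $\mu$ of $L$ is positive on some
compact interval $A\subset(0,\infty)$. By Lemma~\ref{lem-mono}(ii), $V$ does
not vanish in $A$ for large $s$. Hence
$\hat V:=|V|\exp(\frac12\int_1^yb)$ is a positive solution of
$\hat V_s=\hat V_{yy}+q(y,s)\hat V$ there. By Lemma~\ref{lem-lim}, $\hat V$
is bounded and $q(\cdot,s)\to q_\infty$ uniformly in $A$, where
$\partial_y^2+q_\infty$ is conjugate to $L$. Let $\psi\geq0$ be the
principal Dirichlet eigenfunction of $\partial_y^2+q_\infty$. The boundary
terms have a favorable sign, so the weighted mass
$I(s):=\int_A\hat V\psi\,dy>0$ satisfies $I'\geq(\mu-o(1))I$. This
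contradicts the boundedness of $\hat V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-char}]
Assume \eqref{S}.

\emph{Step 1: the profile is strictly monotone.}
The function $\phi'/(2y)=\bar w_t(y,-1)$ is the limit of $(T-t)^2w_t$. By
Lemma~\ref{lem-mono}(ii), it does not change sign. By \eqref{lin}, it solves
a linear homogeneous second order equation, so it vanishes either everywhere
or nowhere. In the former case \eqref{ode} and $\phi>0$ give $\phi\equiv2$,
contrary to Lemma~\ref{lem-notsing}. Hence $\phi'\ne0$ in $(0,\infty)$.

\emph{Step 2: the blow-up is of type I.}
By Step~1, the limit $\phi(0+)$ exists. All $\xi$-derivatives of $\phi$ are
bounded as $\xi\to-\infty$, by interior estimates, and so they tend to zero.
Thus \eqref{ode} gives $\phi(0+)\in\{0,2\}$.

Suppose that $\phi(0+)=2$. Then $\phi-2$ has the sign of $\phi_\xi$, and
$d-4+\phi-y^2/2>0$ for small $y$. By \eqref{ode}, $\phi_{\xi\xi}$ and
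$\phi_\xi$ have opposite signs for small $y$. So $|\phi_\xi|$ stays away
from zero as $\xi\to-\infty$, a contradiction.

Therefore $\phi(0+)=0$ and $\phi'>0$. Lemma~\ref{lem-mono}(i) shows that
$(T-t)w(0,t)$ is bounded. Consequently, $\Psi$ is smooth at the origin, and
$w_\rho\to\bar w$ with all derivatives, locally uniformly in
$$ D:=\bigl([0,\infty)\times(-\infty,0]\bigr)\setminus\{(0,0)\}. $$

\emph{Step 3: the profile is explicit.}
Set $K:=(1/\Psi)'/y$. Then $K\geq\eps$ by Lemma~\ref{lem-SW}. The inequality
$\phi'>0$ means that $K\phi<2$, so $K\leq2/\phi(1)$ for $y\geq1$. Equation
\eqref{eqk} for $\bar w$ takes the form
\begin{equation} \label{odeK}
 (\omega K')'=2\omega\,\frac{\phi'}y\,K\Bigl(K-\frac12\Bigr),
\end{equation}
where
$$ \omega(y):=y^{d+3}\exp\Bigl(-\frac{y^2}4
   +\int_0^y\eta\Psi(\eta)\bigl(1-4K(\eta)\bigr)\,d\eta\Bigr). $$
Since $K>0$ and $\Psi\leq Cy^{-2}$, we have $\omega\leq Cy^Ce^{-y^2/4}$ for
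$y\geq1$.

Suppose that $K(0)\ne1/2$. By \eqref{odeK}, both $K-1/2$ and $K'$ have the
sign of $K(0)-1/2$ for all $y>0$, and $|\omega K'|$ is increasing. Then
$|K'|\geq\delta/\omega$ for $y\geq1$ and some $\delta>0$. This contradicts
the boundedness of $K$. Hence $K(0)=1/2$, and $K\equiv1/2$ by uniqueness for
\eqref{odeK}.

Now \eqref{eqg} gives $(1/\bar w)_t=-(d-2)/2$, so that $\bar w=W$. The
rescaled densities thus converge to $U(r,-t)$ uniformly on the compact arc
$\{r^2-t=1\}\cap D$. Since $U$ is positive there, this is \eqref{fund}.

\smallskip
Conversely, assume \eqref{fund}. Since $dw$ is the mean of $u$ over a ball,
$w_\rho\to W$ locally uniformly in $D$, and hence with all derivatives. The
function $r^2W(r,-1)$ has a positive derivative for $r>0$. Moreover,
$r^2W>2$ for $r=\sqrt{2d}$ and $-1\leq t\leq0$. So \eqref{S} holds with
$r_0=\sqrt{2d}\,\rho$ and $t_0=T-\rho^2$ if $\rho$ is small. Since $W_t>0$,
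we also obtain
\begin{equation} \label{Gamma}
 w_t>0\quad\hbox{on }\
 \Gamma:=\bigl([0,r_0]\times\{t_0\}\bigr)\cup\bigl(\{r_0\}\times[t_0,T]\bigr),
\end{equation}
which will be needed later.
\end{proof}

%=======================================================
\section{Strong thresholds and exceptional solutions} \label{sec-strong}

Quantities related to the data $\tilde u_0\in X$ carry a tilde. The
hypothesis $u_0\prec\tilde u_0$ below holds, in particular, if
$\tilde u_0-u_0$ changes sign once, from positive to negative, and has
nonnegative integral. This corresponds to the situation in
\cite[Proposition~2]{Q}.

\begin{proposition} \label{prop-strong}
If $u_0\prec\tilde u_0$ and $T<\infty$ then $\tilde T<T$.
\end{proposition}

\begin{proof}
Comparison gives $\tilde T\leq T$. Suppose that $\tilde T=T$. By the strong
maximum principle, $\tilde w>w$ on the compact set
$([0,1]\times\{T/2\})\cup(\{1\}\times[T/2,T])$. Hence, if $\sigma>0$ is
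small, $\tilde w(r,t)\geq w(r,t+\sigma)$ on the parabolic boundary of
$[0,1]\times[T/2,T-\sigma)$. The same inequality then holds inside, and
$\tilde T\leq T-\sigma$. This is a contradiction.
\end{proof}

\begin{lemma} \label{lem-curves}
Let $T<\infty$. There is a continuous function $p:[0,T)\to(0,\infty)$ with
$v(p(t),t)>2$. If the blow-up is exceptional then, in addition, there is a
continuous function $q:[0,T)\to(0,\infty)$ such that
$$ q>p,\qquad v(q(t),t)<2,\qquad \liminf_{t\to T}q(t)=0. $$
\end{lemma}

\begin{proof}
We have $v<2$ for large $r$, uniformly in $t$. We also have $v<2$ for small
$r$, locally uniformly in $t<T$. By (Z), there is $t_1<T$ such that, for
$t\in[t_1,T)$, the function $v(\cdot,t)-2$ has a constant number $2n$ of
zeros $\rho_1(t)<\dots<\rho_{2n}(t)$. They are simple and depend
continuously on $t$. By Lemma~\ref{lem-small}(ii), $n\geq1$. Set
$$ p:=\frac{\rho_1+\rho_2}2,\qquad
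   q:=\min\Bigl(2\rho_2,\frac{\rho_2+\rho_3}2\Bigr), $$
where $\rho_3:=\infty$ if $n=1$. Extend $p$ and $q$ to $[0,t_1]$ by (N). The
function $v-2$ is positive along $p$ and negative along $q$. So the two
curves never meet, and $p<q$.

It remains to show that the blow-up is fundamental if $\rho_2\geq\delta>0$
on $[t_1,T)$. The function $v(\cdot,T)$ is analytic and vanishes at
infinity. Hence $v(r_0,T)\ne2$ for some $r_0\in(0,\delta)$. If
$v(r_0,T)<2$ then $r_0<\rho_1(t)$ for $t$ close to $T$, and
Lemma~\ref{lem-small}(i) contradicts $T<\infty$. So $v(r_0,T)>2$. Then
$\rho_1(t)<r_0<\rho_2(t)$ for $t$ close to $T$, and \eqref{S} holds. We
conclude by Theorem~\ref{thm-char}.
\end{proof}

\begin{proposition} \label{prop-nest}
Let $u_0\prec\tilde u_0$ and $T<\infty$. If the blow-up of $\tilde u$ is
exceptional then
$$ \tilde p(t)<\tilde q(t)<p(t)\qquad\hbox{for all }t\in[0,\tilde T). $$
\end{proposition}

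\begin{proof}
We have $v(\tilde q(t),t)\leq\tilde v(\tilde q(t),t)<2<v(p(t),t)$, so the
curves $\tilde q$ and $p$ do not meet. Proposition~\ref{prop-strong} gives
$\tilde T<T$. Hence $p$ has a positive minimum on $[0,\tilde T]$, while
$\liminf_{t\to\tilde T}\tilde q(t)=0$. Thus $\tilde q<p$ at some time, and
therefore at all times.
\end{proof}

%=======================================================
\section{Proofs of Theorems~\ref{thm-gen} and~\ref{thm-ray}} \label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-gen}]
(ii) By compactness, it suffices to consider a neighborhood of one parameter
$\lambda_0$. By (Z), we can fix $t_0\in(0,T(u_0^{\lambda_0}))$ such that all
zeros of $v^{\lambda_0}(\cdot,t_0)-2$ are simple. Let $2n$ be their number.
If $\lambda$ is close to $\lambda_0$ then $v^\lambda(\cdot,t_0)-2$ also has
exactly $2n$ zeros, all simple and close to the former ones. Let
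$\theta_1(\lambda)<\dots<\theta_n(\lambda)$ be those at which the sign
changes from positive to negative. By comparison, each $\theta_j$ is
nondecreasing in $\lambda$.

If the blow-up for $\lambda$ is exceptional then
$(p^\lambda(t_0),q^\lambda(t_0))$ contains one of these zeros, say
$\theta_{j(\lambda)}(\lambda)$. If $\lambda<\lambda'$ are two such
parameters then Proposition~\ref{prop-nest} gives
$$ \theta_{j(\lambda')}(\lambda')<\theta_{j(\lambda)}(\lambda)
   \leq\theta_{j(\lambda)}(\lambda'). $$
Hence $j(\lambda')<j(\lambda)$. So at most $n$ parameters near $\lambda_0$
are exceptional.

(i) Density follows from (ii), applied to $\lambda u_0$ with
$\lambda\in[1,2]$. To prove openness, let the blow-up of $u$ be fundamental.
Choose $r_0,t_0$ such that \eqref{S} and \eqref{Gamma} hold.

For data $\tilde u_0$ near $u_0$, the derivatives of $\tilde w$ on
$\{r_0\}\times[t_0,\tilde T)$ are uniformly bounded. Also $\tilde w\to w$
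with all derivatives on compact subsets of $[0,\infty)\times(0,T)$ as
$\tilde u_0\to u_0$. Consequently, there exist $\kappa,\sigma>0$ such that
the following is true for all $\tilde u_0$ close to $u_0$:
\begin{itemize}
\item $\tilde v(\cdot,t_0)-2$ has exactly one zero in $(0,r_0)$, and it is
simple;
\item $\tilde w_t\geq\kappa$ in $[0,r_0]\times[t_0,t_0+\sigma]$;
\item $\tilde w_t(r_0,t)\geq\kappa$ and $\tilde v(r_0,t)\geq2+\kappa$ for
$t_0\leq t<\min(\tilde T,T+\sigma)$.
\end{itemize}
For the same reasons, after shrinking the neighborhood we have
$|\tilde w-w|<\kappa\sigma$ on $\Gamma\cap\{t<\tilde T\}$.

Suppose that $\tilde T>T+\sigma$. Then $\tilde w(r,t+\sigma)\geq w(r,t)$ on
$\Gamma$, and hence in $[0,r_0]\times[t_0,T)$. This is impossible since $w$
blows up at time $T$. Thus $\tilde T\leq T+\sigma$, and $\tilde u$ satisfies
\eqref{S}. By Theorem~\ref{thm-char}, its blow-up is fundamental.
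\end{proof}

For Theorem~\ref{thm-ray} we need information on global solutions. The first
step of the next proof is a local moment argument of the kind used in
\cite{BKZ}.

\begin{proposition} \label{prop-glob}
There is $C_0=C_0(d)$ such that $v\leq C_0$ whenever $T=\infty$. Each global
solution satisfies $u(0,t)=O(1/t)$, and the set $\{u_0:T(u_0)=\infty\}$ is
open in $X$.
\end{proposition}

\begin{proof}
Given $R>0$, set $G:=e^{-r^2/R^2}$ and
$$ I(t):=\int_0^\infty Gm_r\,dr=\frac2{R^2}\int_0^\infty rGm\,dr. $$
We have $\Delta G\geq-2dR^{-2}G$ and $c_r=-r^{1-d}m$. Integration by parts
and the Cauchy--Schwarz inequality give
$$ \begin{aligned}
 I'&\geq-\frac{2d}{R^2}I+\frac1{R^2}\int_0^\infty r^{2-d}G\,(m^2)_r\,dr \\
 &\geq-\frac{2d}{R^2}I+\frac{d-2}{R^2}\int_0^\infty r^{1-d}Gm^2\,dr
 \geq-\frac{2d}{R^2}I+\frac{\delta_d}{R^d}I^2,
\end{aligned} $$
where $\delta_d>0$ depends only on $d$. If $T=\infty$ then it follows that
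$I\leq2dR^{d-2}/\delta_d$ for all $t$. Since $m(R,t)\leq eI(t)$, we obtain
$v\leq C_0$.

Next we construct a supersolution of \eqref{eqv}. For $z=e^\xi\geq1$ and
$\ell\in(0,1)$, set
$$ h_0(z):=\ell+(C_0+2)z^{2-d}-z^{-B},\qquad B:=C_0+2+d. $$
Then $\ell<h_0\leq C_0+3$, $h_0(1)>C_0$ and
$$ N[h_0]=(B-d+2)(h_0-2-B)z^{-B}+(d-2)\ell(h_0-2). $$
The first term is negative. The second is at most $-(d-2)\ell/2$ where
$h_0\leq3/2$. The set $\{h_0\geq3/2\}$ lies in a compact interval independent
of $\ell$. Hence we can fix $\ell$ so small that $N[h_0]\leq-2\delta$ in
$[1,\infty)$ for some $\delta>0$.

Let $\chi$ be a smooth cut-off function with $0\leq\chi\leq1$, $\chi=1$ on
$[0,1]$ and $\chi=0$ on $[2,\infty)$. Set $h:=\ell+\chi(z/Z)(h_0-\ell)$ with
$Z>1$. Then $N[h]-N[h_0]=O(Z^{2-d})$, so $N[h]\leq-\delta$ if $Z$ is large.
Since $h_\xi$ has compact support, there is $\theta>0$ with
$\theta z^2h_\xi\geq N[h]$. This inequality says that
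$$ \bar v(r,t):=h\bigl(r/\rho(t)\bigr),\qquad
   \rho(t):=\sqrt{2\theta(t_1-t)}, $$
is a supersolution of \eqref{eqv} in $\{r>\rho(t),\ 0<t<t_1\}$.

Let $T=\infty$. Choose $t_1$ so large that
$v\leq\|u_0\|_1r^{2-d}\leq\ell$ for $r\geq\rho(0)$ and all $t$. Then
$v\leq\bar v$ for $t=0$, for large $r$, and for $r=\rho(t)$, where
$\bar v>C_0$. Comparison gives $v\leq\bar v$, and so
$v(\cdot,t_1)\leq\ell<1$. By continuous dependence,
$\tilde v(\cdot,t_1)<2$ for all $\tilde u_0$ close to $u_0$.
Lemma~\ref{lem-small}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ray}]
The solution is global for small $\lambda$ by Lemma~\ref{lem-small}(ii). It
blows up if $\lambda\sup v_\varphi>C_0$. By comparison and
Proposition~\ref{prop-glob}, the set of $\lambda$ with $T=\infty$ is an open
interval $(0,\lambda^*)$, and (i) follows. The function $\lambda^*\varphi$
is a limit of data of global solutions. So Theorem~\ref{thm-gen}(i)
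implies~(ii).

To prove (iii), let $\lambda^*=\lambda_0<\lambda_1<\dots<\lambda_j$, where
the blow-up is exceptional for $\lambda_1,\dots,\lambda_j$. Denote by
$p_i,q_i$ the values at $t=0$ of the curves in Lemma~\ref{lem-curves} for
the parameter $\lambda_i$. By Proposition~\ref{prop-nest},
$$ p_j<q_j<p_{j-1}<q_{j-1}<\dots<q_1<p_0. $$
In addition, for $i=1,\dots,j$,
$$ v_\varphi(q_i)<\frac2{\lambda_i}
   <\min\bigl(v_\varphi(p_i),v_\varphi(p_{i-1})\bigr). $$
Hence no interval on which $v_\varphi$ is unimodal contains two of the
points $p_0,\dots,p_j$. Therefore $j+1\leq n$.
\end{proof}

\begin{example} \label{exam}
Let $\varphi\in X$, and assume that $\log\varphi$ is a concave function of
$\log r$ on the set where $\varphi>0$. This holds for all log-concave
$\varphi\in X$, and also for $\varphi=(1+|x|^2)^{-\beta}$ with $\beta>d/2$.
Then $\varphi(\theta r)/\varphi(r)$ is nondecreasing in $r$ for each
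$\theta\in(0,1)$. Consequently,
$$ \frac{rv_\varphi'(r)}{v_\varphi(r)}
   =2-d+\Bigl(\int_0^1\theta^{d-1}\frac{\varphi(\theta r)}{\varphi(r)}
    \,d\theta\Bigr)^{-1} $$
is nonincreasing; outside the support of $\varphi$ it equals $2-d$. Thus
$v_\varphi$ is unimodal. By Theorem~\ref{thm-ray}, the solution with data
$\lambda\varphi$ decays if $\lambda<\lambda^*$, has exceptional blow-up if
$\lambda=\lambda^*$, and satisfies \eqref{fund} for every
$\lambda>\lambda^*$. \qed
\end{example}

%----------------------------
\begin{thebibliography}{99}

\bibitem{An}
S. Angenent, The zero set of a solution of a parabolic equation,
\textit{J. Reine Angew. Math.} \textbf{390} (1988), 79--96.

\bibitem{BZ}
X. Bai and M. Zhou, Exact blow-up profiles for the parabolic-elliptic
Keller--Segel system in dimensions $N\geq3$, Preprint (2024).

\bibitem{Bi}
P. Biler, \textit{Singularities of solutions to chemotaxis systems},
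De Gruyter, Berlin, 2020.

\bibitem{BKZ}
P. Biler, G. Karch and J. Zienkiewicz, Optimal criteria for blowup of radial
and $N$-symmetric solutions of chemotaxis systems,
\textit{Nonlinearity} \textbf{28} (2015), 4369--4387.

\bibitem{BCKSV}
M.P. Brenner, P. Constantin, L.P. Kadanoff, A. Schenkel and
S.C. Venkataramani, Diffusion, attraction and collapse,
\textit{Nonlinearity} \textbf{12} (1999), 1071--1098.

\bibitem{CP}
X.-Y. Chen and P. Pol\'a\v cik, Asymptotic periodicity of positive solutions
of reaction diffusion equations on a ball,
\textit{J. Reine Angew. Math.} \textbf{472} (1996), 17--51.

\bibitem{CGMN}
C. Collot, T.-E. Ghoul, N. Masmoudi and V.T. Nguyen, Collapsing-ring blowup
solutions for the Keller--Segel system in three dimensions and higher,
\textit{J. Funct. Anal.} \textbf{285} (2023), 110065.

\bibitem{CZ}
C. Collot and K. Zhang, On the stability of type I self-similar blowups for
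the Keller--Segel system in three dimensions and higher, Preprint (2024).

\bibitem{ESS}
L. Escauriaza, G. Seregin and V. \v Sver\'ak, Backward uniqueness for
parabolic equations,
\textit{Arch. Ration. Mech. Anal.} \textbf{169} (2003), 147--157.

\bibitem{Fr}
A. Friedman, On the regularity of the solutions of nonlinear elliptic and
parabolic systems of partial differential equations,
\textit{J. Math. Mech.} \textbf{7} (1958), 43--59.

\bibitem{GMS}
Y. Giga, N. Mizoguchi and T. Senba, Asymptotic behavior of type I blowup
solutions to a parabolic-elliptic system of drift-diffusion type,
\textit{Arch. Ration. Mech. Anal.} \textbf{201} (2011), 549--573.

\bibitem{GS}
I. Glogi\'c and B. Sch\"orkhuber, Stable singularity formation for the
Keller--Segel system in three dimensions,
\textit{Arch. Ration. Mech. Anal.} \textbf{248} (2024), Paper No.~4.

\bibitem{HMV}
M.A. Herrero, E. Medina and J.J.L. Vel\'azquez, Self-similar blow-up for a
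reaction-diffusion system,
\textit{J. Comput. Appl. Math.} \textbf{97} (1998), 99--119.

\bibitem{LZ}
Z. Li and T. Zhou, Nonradial stability of self-similar blowup to
Keller--Segel equation in three dimensions, Preprint (2025).

\bibitem{Ma}
H. Matano, Nonincrease of the lap-number of a solution for a one-dimensional
semilinear parabolic equation,
\textit{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} \textbf{29} (1982), 401--441.

\bibitem{MM09}
H. Matano and F. Merle, Classification of type I and type II behaviors for a
supercritical nonlinear heat equation,
\textit{J. Funct. Anal.} \textbf{256} (2009), 992--1064.

\bibitem{MM11}
H. Matano and F. Merle, Threshold and generic type I behaviors for a
supercritical nonlinear heat equation,
\textit{J. Funct. Anal.} \textbf{261} (2011), 716--748.

\bibitem{MS07}
N. Mizoguchi and T. Senba, Type-II blowup of solutions to an
elliptic-parabolic system,
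\textit{Adv. Math. Sci. Appl.} \textbf{17} (2007), 505--545.

\bibitem{MS11}
N. Mizoguchi and T. Senba, A sufficient condition for type I blowup in a
parabolic-elliptic system,
\textit{J. Differential Equations} \textbf{250} (2011), 182--203.

\bibitem{NS}
Y. Naito and T. Senba, Blow-up behavior of solutions to a parabolic-elliptic
system on higher dimensional domains,
\textit{Discrete Contin. Dyn. Syst.} \textbf{32} (2012), 3691--3713.

\bibitem{Q}
P. Quittner, Threshold and strong threshold solutions of a semilinear
parabolic equation, \textit{Adv. Differential Equations} \textbf{22} (2017),
433--456. (Statements are numbered as in the arXiv version of May 2016.)

\bibitem{Se}
T. Senba, Blowup behavior of radial solutions to J\"ager--Luckhaus system in
high dimensional domains,
\textit{Funkcial. Ekvac.} \textbf{48} (2005), 247--271.

\bibitem{SW}
Ph. Souplet and M. Winkler, Blow-up profiles for the parabolic-elliptic
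Keller--Segel system in dimensions $n\geq3$,
\textit{Comm. Math. Phys.} \textbf{367} (2019), 665--681.

\end{thebibliography}

\end{document}
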